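\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pd}{\partial}
\newcommand{\be}{\mathbf e}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Selection of pulled pattern-forming fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

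\begin{document}
\maketitle

\begin{abstract}
We prove that a marginally spectrally stable pulled front which creates a stable periodic pattern attracts an open set of steep initial data. The result holds for semilinear parabolic systems of any order on the line, and includes the logarithmic corrections to the position and the phase of the front. We verify its hypotheses for the Swift--Hohenberg equation near onset, and for the complex Ginzburg--Landau equation whenever the selected plane wave is diffusively stable and has nonzero wave number. The proof splits the problem into time shifted equations and scalar compensation equations.
\end{abstract}

\section{Introduction}

We study the invasion of an unstable state by a periodic pattern in the parabolic system
\begin{equation}\label{eq}
\pd_tu=\CP(\pd_x)u+f(u)\quad\text{in $\R$ for $t>0$},\qquad u|_{t=0}=u_0 .
\end{equation}
Here $u(x,t)\in\R^n$, the polynomial $\CP(\nu)=\sum_{j=0}^{2m}P_j\nu^j$ has real $n\times n$ coefficients, the symmetric part of $(-1)^{m+1}P_{2m}$ is positive definite, and $f$ is smooth with $f(0)=0$ and $f'(0)=0$. The two standard examples are the Swift--Hohenberg and complex Ginzburg--Landau equations:
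\begin{align}
\pd_tu&=-(1+\pd_x^2)^2u+\varepsilon^2u-u^3,&&u\in\R,\label{SH}\\
\pd_tu&=(1+i\alpha)\pd_x^2u+(1+i\omega_0)u-(1+i\beta)|u|^2u,&&u\in\mathbb C\simeq\R^2.\label{CGL}
\end{align}
Multiplying $u$ by $e^{i\omega't}$ changes $\omega_0$ at will, so we fix $\omega_0=1-\alpha$.

In 1983, Dee and Langer \cite{DL} predicted that steep initial data for \eqref{SH} spread at the speed at which the linearization at $u=0$ is marginally stable, and that the oscillation of the leading edge fixes the wavelength of the pattern left behind. Nozaki and Bekki \cite{NB} made the corresponding prediction for \eqref{CGL}. Fronts with this speed are called \emph{pulled}, and the prediction is known as the \emph{marginal stability conjecture}; see \cite{vS}. Formal asymptotics \cite{EvS,SSES} add logarithmic corrections to the position and the phase.

For fronts that leave a constant state behind, much is known. Bramson \cite{Br} found the logarithmic delay in the Fisher--KPP equation, and Hamel, Nolen, Roquejoffre and Ryzhik \cite{HNRR} derived it from a heat equation with a Dirichlet condition. Avery and Scheel \cite{AS} removed the need for a comparison principle. They call a front \emph{selected} if it attracts an open set of data containing data that vanish on a half line, and they proved selection for rigid pulled fronts with an exponentially stable wake. Avery \cite{Av} extended this to systems.

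For pattern-forming fronts, most results concern existence and stability. Collet and Eckmann \cite{CE1} and Eckmann and Wayne \cite{EW} constructed modulated fronts of \eqref{SH} for small $\varepsilon$. Eckmann and Schneider \cite{ES} proved the stability of fronts faster than the predicted one, and Collet and Eckmann \cite{CE3} bounded the spreading speed from above. Avery, Carter, de Rijk and Scheel \cite{ACRS1} proved the stability of rigid pulled pattern-forming fronts in the FitzHugh--Nagumo system, under localized perturbations which do not produce steep data. They noted in January 2026 that the conjecture had not been verified for any pattern-forming front \cite{ACRS2}. Since then, Avery, Carter and de Rijk \cite{ACR} have proved selection of \emph{pushed} pattern-forming fronts in that system. To our knowledge, the pulled case has remained open.

We prove selection of time periodic pulled pattern-forming fronts. The difficulty is that both ends of the front carry essential spectrum touching the imaginary axis. Moreover, the logarithmic delay in general feeds an unbounded phase shift into the wake.

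Our starting point is a device of Murata and Shibata \cite{MS}. To solve $\pd_tu-Au=F$ without a spectral gap, they write $u=u_1+u_2$, where
\[
\pd_tu_1+\lambda u_1-Au_1=F,\qquad \pd_tu_2-Au_2=\lambda u_1 .
\]
The \emph{time shifted} equation for $u_1$ is exponentially stable and inherits any polynomial weight from $F$. Only the \emph{compensation} equation for $u_2$ requires decay estimates. In \cite{MS} the shift $\lambda$ is large; we take it small. Then $\lambda u_1$ is still bounded by $F$, and it is close to a slowly varying multiple of the neutral mode. We can therefore replace the compensation equation by a scalar equation for the amplitude of that mode, and return the small error to $F$. In the wake this scalar equation is a viscous Hamilton--Jacobi equation. In the leading edge it is a heat equation with a Dirichlet condition. No decay estimate for the linearization at the front itself is needed.

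Several other ingredients are borrowed. The Dirichlet description of the leading edge comes from \cite{EvS,HNRR,AS}, and the modulation ansatz in the wake from \cite{DSSS}. The $L_\infty$ theory of wave trains was developed by de Rijk \cite{dR} and, for large phase modulations, by Alexopoulos and de Rijk \cite{AdR}. De Rijk and van Winden \cite{dRW} combine modulation with forcing to track bistable fronts.

We now fix notation. We write $\T=\R/2\pi\mathbb Z$, $\langle y\rangle=(1+y^2)^{1/2}$ and $J=2m+2$. The supremum norm on $\R$ is $\|\cdot\|$, the $C_b^j(\R)$ norm is $\|\cdot\|_j$, and $\tn{\cdot}$ is the supremum over the space-time domain under consideration. Solutions with bounded forcing are mild solutions, and we freely use the short time and interior estimates for parabolic systems \cite{Ei}. Constants $C$ depend only on the system and the front, unless subscripts indicate otherwise. We fix a smooth cutoff $\chi$ with $\chi=0$ for $y\le1$ and $\chi=1$ for $y\ge2$, and put $\chi_-(y)=\chi(-y)$.

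Given a speed $c>0$, set $\CA(\nu)=\CP(\nu)+c\nu I$. In the frame $\xi=x-ct$, equation \eqref{eq} reads
\[
\CN(u):=\pd_tu-\CA(\pd_\xi)u-f(u)=0 .
\]
Our hypotheses are as follows.

\begin{itemize}
\item[(H1)] \emph{Marginal stability of the leading edge.} There are $\eta,\omega>0$ and $k\in\R$ such that, with $\nu_*=-\eta+ik$, the number $i\omega$ is an algebraically simple eigenvalue of $\CA(\nu_*)$. It continues to an eigenvalue $i\omega+dz^2+O(z^3)$ of $\CA(\nu_*+z)$, with $\RE d>0$. Except for $\pm i\omega$ at $\ell=\pm k$, all eigenvalues of $\CA(-\eta+i\ell)$, $\ell\in\R$, have negative real part.

\item[(H2)] \emph{Existence of the front.} There is a smooth solution $q(y,\tau)$ of $\omega q_\tau=\CA(\pd_y)q+f(q)$ on $\R\times\T$ such that, together with all derivatives,
\begin{align*}
q&=\RE\{e^{\nu_*y+i\tau}(y\be_0+\be_1)\}+O(e^{-(\eta+\mu)y})&&(y\to\infty),\\
q&=U(\kappa y+\tau)+O(e^{\mu y})&&(y\to-\infty).
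\end{align*}
Here $\mu>0$, $\kappa\ne0$, $U\in C^\infty(\T)$ is not constant, and $\be_0+z\be_1+z^2\be_2+\cdots$, $\be_0\neq0$, is an analytic eigenvector for the eigenvalue in (H1).

\item[(H3)] \emph{Stability of the wake.} For $|\ell|\le|\kappa|/2$, the spectrum of
\[
L(\ell)=\CA(\kappa\pd_\theta+i\ell)-\omega\pd_\theta+f'(U)\quad\text{on }L_2(\T)
\]
has negative real part, except for an algebraically simple eigenvalue $0$ at $\ell=0$. It continues to $\Lambda(\ell)=-ic_g\ell-d_-\ell^2+O(\ell^3)$, with $c_g<0<d_-$.

\item[(H4)] \emph{No unstable eigenvalue or resonance.} If $|\rho|\ge1$ and a complex solution of $\pd_tp=\CA(\pd_y)p+f'(q(y,\omega t))p$ satisfies $p(t+2\pi/\omega)=\rho p(t)$ and $|p(y,0)|\le C\min(e^{-\eta y},e^{-\mu y})$ for all $y$, then $p=0$.
\end{itemize}
Decreasing $\mu$ weakens both (H2) and (H4), so we may take $\mu\le\eta/3$ as small as we wish. Set
\begin{gather*}
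E[b]=\be_0b+\be_1\pd_yb+\be_2\pd_y^2b,\qquad \tau_T=\omega T-\frac{3k}{2\eta}\log T,\\
u_T(y)=q(y,\tau_T)+\chi(y)\RE\bigl\{e^{\nu_*y+i\tau_T}E[ye^{-y^2/(4dT)}-y]\bigr\},\\
\|v\|_Y=\sum_{j\le2m}\bigl\|(1+e^{\eta y}\langle y\rangle^5)\pd_y^jv\bigr\| .
\end{gather*}
Thus $u_T$ is the front with a Gaussian factor inserted in its leading edge. Our main results are the following.

\begin{thm}\label{main}
Assume {\rm(H1)--(H4)}. Let $T$ be sufficiently large and let $\|u_0-u_T\|_Y<1/T$. Then the solution of \eqref{eq} is global and bounded. There are $x_\infty,\tau_\infty\in\R$ such that, with
\[
x_*(t)=ct-\frac3{2\eta}\log t+x_\infty,\qquad \tau_*(t)=\omega t-\frac{3k}{2\eta}\log t+\tau_\infty,
\]
we have, for every $L>0$ and $t\ge2$,
\begin{equation}\label{conv}
\sup_{y\ge-L}|u(x_*(t)+y,t)-q(y,\tau_*(t))|\le C_{L,T}\,t^{-1/2}.
\end{equation}
Moreover, there is a real function $\phi_*$ with $\|\pd_y\phi_*(t)\|\le C_Tt^{-1/2}\log t$ such that
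\begin{equation}\label{wakeconv}
|u(x_*(t)+y,t)-U(\kappa y+\phi_*(y,t))|\le C_T(t^{-1/2}\log t+e^{\mu y})\qquad(y\le0,\ t\ge2).
\end{equation}
\end{thm}

\begin{thm}\label{examples}
Hypotheses {\rm(H1)--(H4)}, and hence the conclusions of Theorem \ref{main}, hold in the following cases.

{\rm(1)} Equation \eqref{SH} with sufficiently small $\varepsilon>0$. Here
\[
\varepsilon^2=4\eta^2+24\eta^4,\quad k=\sqrt{1+3\eta^2},\quad c=8\eta(1+4\eta^2),\quad\omega=8\eta k^3,\quad\kappa=\omega/c .
\]

{\rm(2)} Equation \eqref{CGL} with $\alpha+\beta\ne0$, provided that
\begin{equation}\label{stab}
(1+\alpha^2)\ell^2+2(1+\alpha\beta)r^2>4\kappa^2\Bigl[1+\Bigl(\frac{\alpha\ell^2+\beta r^2}{\ell^2+r^2}\Bigr)^2\Bigr]\quad\text{for all }\ell\in\R .
\end{equation}
Here $\eta=(1+\alpha^2)^{-1/2}$, $k=\alpha\eta$, $c=2/\eta$, $\omega=1$, $U(\theta)=re^{i\theta}$, and
\[
\kappa=\frac{\alpha+\beta}{\sqrt{1+\alpha^2}+\sqrt{1+\beta^2}},\qquad r^2=1-\kappa^2 .
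\]
\end{thm}

\begin{remark}
(1) The function $u_T$ and its derivatives are $o(e^{-\eta y}y^{-5})$ as $y\to\infty$. Hence the open ball in Theorem \ref{main} contains data that vanish on a right half line, and the front is selected in the sense of \cite{AS}. The theorem is local in the data: it does not cover every steep datum. Rigid fronts ($\omega=0$) are not treated.

(2) A tail of the form $(ay+b)\be_0+a\be_1$ with $a\ne0$ reduces to (H2) on multiplying the eigenvector by $a+bz$. The symmetry modes $q_y$ and $q_\tau$ are of size $ye^{-\eta y}$, so they do not violate (H4).

(3) Condition \eqref{stab} says exactly that the selected plane wave is diffusively stable. It holds, for instance, if $|\alpha|,|\beta|\le1/2$. Indeed, then $\kappa^2\le1/5$, the left side is at least $6/5$, and the right side is at most $1$.
\end{remark}

Section \ref{s2} estimates the time shifted equations, and Section \ref{s3} the compensation equations. Theorem \ref{main} is proved in Section \ref{s4}, and Theorem \ref{examples} in Section \ref{s5}.

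\section{Estimates for the time shifted equations}\label{s2}

Choose a smooth weight $\varpi>0$ with $\varpi=e^{\eta y}$ for $y\ge0$ and $\varpi=e^{\mu y}$ for $y\le-1$, and put
\[
\CL_\tau=\varpi\bigl(\CA(\pd_y)+f'(q(\cdot,\tau))\bigr)\varpi^{-1}.
\]
We need local operators that measure the amplitude of the neutral mode at each end.

Let $\psi_-\in C_0^\infty(\R)$ be nonnegative, and at least $1$ on an interval of length $4\pi/|\kappa|$. For a phase $\theta(\xi)$ with $|\theta_\xi-\kappa|\le|\kappa|/2$, set
\[
\Pi_-w=\frac{\psi_-*(U'(\theta)\cdot w)}{\psi_-*|U'(\theta)|^2},\qquad Z_-g=U'(\theta)g .
\]
The denominator is bounded below, and $\Pi_-U'(\theta)=1$.

Let $\be^*$ be the left eigenvector of $\CA(\nu_*)$ for $i\omega$ with $\be^*\be_0=1$. Choose $\psi_+\in C_0^\infty(\R)$ with $\int\psi_+=1$ and, if $k\ne0$, with $\int\psi_+e^{2iky}dy=0$. If $k=0$, then $\be^*\overline{\be_0}=0$, because $\overline{\be_0}$ belongs to the eigenvalue $-i\omega$. In both cases, for constant $a\in\mathbb C$,
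\begin{equation}\label{recover}
2\psi_+*\bigl(e^{-iky-i\tau}\be^*\RE\{e^{iky+i\tau}a\be_0\}\bigr)=a .
\end{equation}
Set
\[
\Pi_+w=2\chi\,\psi_+*(e^{-iky-i\tau}\be^*w),\qquad Z_+g=\chi\RE\{e^{iky+i\tau}g\be_0\}.
\]
If $\psi_\pm$ are supported in $(-r_0,r_0)$, then
\begin{equation}\label{local}
|\pd^j\Pi_\pm w(y)|\le C\sup_{|y'-y|\le r_0}|w(y')|\qquad(0\le j\le J).
\end{equation}
The distance of $w$ from a slowly modulated neutral mode is measured by
\[
\CD_\pm(w)=\|w-Z_\pm\Pi_\pm w\|+\sum_{j=1}^J\|\pd^j\Pi_\pm w\|\le C\|w\| .
\]

\begin{thm}\label{shift}
There is a function $\gamma(\lambda)$, with $\gamma(\lambda)\to0$ as $\lambda\to0$, such that the following holds. Let $0<\lambda\le1$ and $0\le\delta\le\min(\lambda,|\kappa|/2)$. Let $W$ be a bounded real solution on $\R\times[T,t_1]$ of one of the problems
\begin{align}
&\bigl(\pd_t+\lambda-\CA(\pd_\xi)-f'(U(\theta))\bigr)W=F,&&|\theta_\xi-\kappa|+|\theta_t-\omega|\le\delta,\label{sh-}\\
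&(\pd_t+\lambda-\CL_{\tau(t)})W=F,&&|\dot\tau-\omega|\le\delta.\label{sh+}
\end{align}
Then, with $\CD=\CD_-$ for \eqref{sh-} and $\CD=\CD_+$ for \eqref{sh+},
\begin{equation}\label{shest}
\begin{aligned}
\lambda\tn W&\le C\tn F+C_\lambda(\|W(T)\|+\delta\tn W),\\
\sup_t\CD(\lambda W(t))&\le\gamma(\lambda)\tn F+C_\lambda(\|W(T)\|+\delta\tn W).
\end{aligned}
\end{equation}
The constants are independent of $T$ and $t_1$, and $C$ is independent of $\lambda$.
\end{thm}

We postpone the proof and first study the limiting problems.

\subsection{Green's functions at the two ends}

Let $\bar\theta=\kappa y+\omega t+\theta_0$ with constant $\theta_0$, and put
\[
L_-=\CA(\pd_y)+f'(U(\bar\theta)),\qquad\CL_-=e^{\mu y}L_-e^{-\mu y},\qquad\CL_+=\CA(\pd_y-\eta).
\]
Let $G_-$ and $G_+$ be the Green's functions of $\pd_t-L_-$ and $\pd_t-\CL_+$. Let $U^*$ span the kernel of $L(0)^*$, normalized so that $U^*\cdot U'$ has mean $1$. With $d_+=d$, put $H_\sigma^\pm(y)=(4\pi d_\pm\sigma)^{-1/2}e^{-y^2/(4d_\pm\sigma)}$.

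\begin{lem}\label{green}
There are $\zeta_0,K_0>0$ such that, for $\sigma=t-t'\ge1$, $0\le\zeta\le\zeta_0$ and $z=y-y'-c_g\sigma$,
\begin{gather}
\bigl|G_-(y,t;y',t')-U'(\bar\theta(y,t))U^*(\bar\theta(y',t'))^TH_\sigma^-(z)\bigr|\le C\sigma^{-1}e^{K_0\zeta^2\sigma-\zeta|z|},\label{G-}\\
\bigl|G_+(y,\sigma)-2\RE\{e^{iky+i\omega\sigma}\be_0\be^*H^+_\sigma(y)\}\bigr|\le C(1+|y|)\sigma^{-3/2}e^{-\zeta_0|y|/\sqrt\sigma}.\label{G+}
\end{gather}
\end{lem}

\begin{proof}
Let $K_\sigma(\ell;\theta,\theta')$ be the kernel of $e^{\sigma L(\ell)}$ with respect to $d\theta'/2\pi$. The Bloch representation is
\[
G_-=\frac1{2\pi}\int_{|\ell|\le|\kappa|/2}e^{i\ell(y-y')}K_\sigma(\ell;\bar\theta(y,t),\bar\theta(y',t'))\,d\ell .
\]
The integrand is entire in $\ell$. It is $\kappa$-periodic, since $L(\ell+\kappa)=e^{-i\theta}L(\ell)e^{i\theta}+i\omega$. We may thus replace $\ell$ by $\tilde\ell=\ell+i\zeta\operatorname{sgn}z$.

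The operators $L(\tilde\ell)$ form an analytic family of elliptic operators on $\T$. Their semigroups are analytic and map $L_1$ to $L_\infty$ for positive times. By (H3), perturbation theory and compactness, for small $\ell_0$ and then small $\zeta_0$ there is $\delta_0>0$ with
\[
K_\sigma(\tilde\ell)=1_{|\ell|\le\ell_0}e^{\sigma\Lambda(\tilde\ell)}P(\tilde\ell)+O(e^{-\delta_0\sigma}),\qquad P(\tilde\ell)=U'(\theta)U^*(\theta')^T+O(|\tilde\ell|),
\]
uniformly in $\theta,\theta'$. Decrease $\zeta_0$ so that $|c_g|\zeta_0\le\delta_0/2$. For $|\ell|\le\ell_0$,
\begin{align*}
\bigl|e^{\sigma(\Lambda(\tilde\ell)+ic_g\tilde\ell)}P(\tilde\ell)-e^{-d_-\sigma\tilde\ell^2}P(0)\bigr|
&\le C(|\tilde\ell|+\sigma|\tilde\ell|^3)e^{-d_-\sigma\ell^2/2+C\sigma\zeta^2}\\
&\le C\sigma^{-1/2}e^{-d_-\sigma\ell^2/4+K_0\sigma\zeta^2}.
\end{align*}
Multiply by $e^{i\tilde\ell z}$ and integrate. The remainder in $K_\sigma$ and the Gaussian integral over $|\ell|>\ell_0$ have an extra factor that is exponentially small in $\sigma$. This proves \eqref{G-}.

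For $G_+=(2\pi)^{-1}\int e^{i\ell y}e^{\sigma\CA(-\eta+i\ell)}d\ell$, we shift the contour by $i\zeta_0\sigma^{-1/2}\operatorname{sgn}y$. By (H1) and parabolicity, everything is exponentially small in $\sigma$ except the two critical eigenvalues near $\ell=\pm k$. Near $\ell=k$, put $\nu=i(\tilde\ell-k)$, let $P_+(\nu)$ be the spectral projection, and let $d_3$ be the cubic coefficient of the eigenvalue. The critical term equals
\[
e^{i\omega\sigma+d\sigma\nu^2}\bigl(\be_0\be^*+\nu P_+'(0)+\sigma d_3\nu^3\be_0\be^*\bigr)+O\bigl(\sigma^{-1}e^{-\delta_0\sigma(\ell-k)^2}\bigr),
\]
for some $\delta_0>0$. The error contributes $O(\sigma^{-3/2}e^{-\zeta_0|y|/\sqrt\sigma})$. The two corrections contribute multiples of $\pd_yH_\sigma^+$ and $\sigma\pd_y^3H_\sigma^+$, which are $O(|y|\sigma^{-3/2}e^{-\zeta_0|y|/\sqrt\sigma})$. The point $\ell=-k$ gives the conjugate terms.
\end{proof}

Together with the short time bounds, Lemma \ref{green} has three consequences.

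\begin{itemize}
\item[(G1)] Taking $\zeta=\zeta_0\sigma^{-1/2}$, we see that the $L_1$ norms of the left sides of \eqref{G-} and \eqref{G+} are $O(\sigma^{-1/2})$ for all $\sigma>0$. Also $\int|G_\pm|\le C$ and $\int|G_-||y-y'|\,dy'\le C(1+\sigma)$.

\item[(G2)] Taking $\zeta=2\mu$, we get $\int|G_-|e^{\mu(y-y')}dy'\le C_\mu e^{\mu(c_g+(4K_0+d_-)\mu)\sigma}$. We fix $\mu$ so small that $2\mu\le\zeta_0$ and the exponent is negative. Then $\pd_t-\CL_-$ is exponentially stable on $L_\infty$.

\item[(G3)] A bounded real solution of $\pd_tw=\CL_+w$ for $t\le t_0$ equals $\RE\{e^{iky+i\omega t}a\be_0\}$ with constant $a$. Indeed, evolving from time $t-\sigma$ gives this form up to $O(\sigma^{-1/2})$, with a bounded amplitude whose $y$-derivative is $O(\sigma^{-1/2})$. Letting $\sigma\to\infty$ makes $a$ independent of $y$, and uniqueness makes it independent of $t$.
\end{itemize}

\subsection{The linearization at the front}

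Write $\CL=\CL_{\omega t}$ and $t_*=2\pi/\omega$. Let $\Phi(t,t')$ be the evolution of $\pd_t-\CL$ on $L_\infty$, and let $\CM=\Phi(t_*,0)$. If $y_j\to\pm\infty$, a subsequence of the translates of $\CL$ by $y_j$ converges locally uniformly to $\CL_\pm$, for some $\theta_0$.

\begin{lem}\label{liouville}
For every $\lambda>0$ we have $\|\Phi(t,t')\|\le C_\lambda e^{\lambda(t-t')/2}$. Every bounded solution of $\pd_tw=\CL w$ on $\R\times\R$ vanishes.
\end{lem}

\begin{proof}
Let $\Omega=\{|\rho|\ge1\}\setminus\{1\}$. Suppose that $\rho\in\Omega$, $\|w_j\|=1$ and $(\CM-\rho)w_j\to0$. Choose $y_j$ with $|\CM w_j(y_j)|\ge1/2$. By interior estimates, a subsequence of the translates of $\Phi(t,0)w_j$ by $y_j$ converges to some $w\ne0$ with $w(t+t_*)=\rho w(t)$. Extended by this relation, $w$ is bounded for $t\le0$. It solves $\pd_tw=\CL w$ (up to a translation), $\pd_tw=\CL_-w$ or $\pd_tw=\CL_+w$. These cases are excluded by (H4), (G2) and (G3), respectively; in the last case $w$ would be $t_*$-periodic.

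Thus $\Omega$ contains no approximate eigenvalue, and hence no boundary point of the spectrum of $\CM$. Being connected and unbounded, it lies in the resolvent set. So the spectral radius is at most $1$, which gives the first assertion.

If $w$ is bounded on $\R\times\R$, the distribution $\hat w(\alpha)=\sum_jw(jt_*)e^{-ij\alpha}$ on $\T$ satisfies $(\CM-e^{i\alpha})\hat w=0$. It is therefore supported at $\alpha=0$. Every linear functional of $w(jt_*)$ is then a bounded polynomial in $j$, hence constant. So $w$ is periodic, and it vanishes by (H4).
\end{proof}

The next lemma is a substitute for the maximum principle in the leading edge.

\begin{lem}\label{halfline}
Let $0<\lambda\le1$, and let $w$ be a bounded real solution of $(\pd_t+\lambda-\CL)w=F$ on $\R\times\R$. Then
\[
\tn w\le C\bigl(\lambda^{-1}\tn F+\tn{e^{-\mu|y|}w}\bigr).
\]
\end{lem}

\begin{proof}
Denote the bracket on the right by $S$. By (H2), $\mu\le\eta/3$ and interior estimates on $|y|\le2$,
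\[
|(\pd_t+\lambda-\CL_-)(\chi_-w)|\le CS,\qquad(\pd_t+\lambda-\CL_+)(\chi w)=\chi F+h,\quad|h|\le CSe^{-\mu|y|}.
\]
By (G2), $\tn{\chi_-w}\le CS$. By (G1), the contribution of $\chi F$ to $\chi w$ is $O(\lambda^{-1}\tn F)$.

For the contribution of $h$, note that the right side of \eqref{G+} has a $\sigma$-integral over $(1,\infty)$ that is bounded uniformly in $y$. Also $\int_0^\infty|\pd_yH_\sigma^+(y)|\,d\sigma\le C$, and hence
\begin{equation}\label{Hdiff}
\int_0^\infty|H_\sigma^+(y-y')-H_\sigma^+(y)|\,d\sigma\le C|y'| .
\end{equation}
It follows that
\[
\chi w=\RE\{e^{iky+i\omega t}a\be_0\}+O(S),\qquad a(y,t)=\int_0^\infty e^{-\lambda\sigma}H_\sigma^+(y)b(t-\sigma)\,d\sigma,
\]
where $b(t)=2\int e^{-iky'-i\omega t}\be^*h(y',t)\,dy'=O(S)$.

On $[-2r_0,0]$ we have $\chi w=0$ and, by \eqref{Hdiff}, $a(y,t)=a(0,t)+O(S)$. So \eqref{recover} gives $|a(0,t)|\le CS$. For $y>0$,
\[
a(y,t)=\int_0^\infty e^{-\lambda\sigma}\frac y\sigma H_\sigma^+(y)\,a(0,t-\sigma)\,d\sigma .
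\]
Indeed, the Laplace transforms in $\sigma$ of $H_\sigma^+(y)$ and $(y/\sigma)H_\sigma^+(y)$ are $(4dz)^{-1/2}e^{-y\sqrt{z/d}}$ and $e^{-y\sqrt{z/d}}$. Since $\int_0^\infty(y/\sigma)|H_\sigma^+(y)|\,d\sigma=C$, we obtain $|a|\le CS$ for $y>0$.
\end{proof}

\subsection{A proof of Theorem \ref{shift}}

\emph{Problem \eqref{sh-}.} Fix $(\xi_0,t_0)$ and choose $\theta_0$ so that $\bar\theta=\theta$ at this point. Then $|\theta-\bar\theta|\le\delta(|\xi-\xi_0|+|t-t_0|)$. We apply Duhamel's formula with the kernel $e^{-\lambda\sigma}G_-$ and treat $(f'(U(\theta))-f'(U(\bar\theta)))W$ as a source. By (G1), for $|\xi-\xi_0|\le r_0$,
\[
\lambda W(\xi,t_0)=U'(\bar\theta)a(\xi)+O\bigl(\lambda^{1/2}\tn F+C_\lambda(\|W(T)\|+\delta\tn W)\bigr),
\]
where
\[
a(\xi)=\lambda\int_0^{t_0-T}e^{-\lambda\sigma}\bigl(H_\sigma^-*(U^*(\bar\theta)\cdot F)(t_0-\sigma)\bigr)(\xi-c_g\sigma)\,d\sigma .
\]
We have $|a|\le C\tn F$ and $|a'|\le C\lambda^{1/2}\tn F$. Since $\delta\le\lambda$, we may replace $U'(\bar\theta)a(\xi)$ by $U'(\theta)a(\xi_0)$ with the same error. Now $\Pi_-U'(\theta)=1$ and \eqref{local} give \eqref{shest}, with $\gamma(\lambda)=C\lambda^{1/2}$.

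\emph{Problem \eqref{sh+}.} First let $w$ be a bounded solution of $(\pd_t+\lambda-\CL)w=F$ on $\R\times\R$. We claim that
\begin{equation}\label{entire}
\lambda\tn w\le C\tn F,\qquad\sup_t\CD_+(\lambda w(t))\le\gamma(\lambda)\tn F .
\end{equation}

If the first bound fails, there are sequences with $\tn{w_j}=1$ and $\lambda_j^{-1}\tn{F_j}\to0$. By Lemma \ref{halfline}, $|w_j(y_j,t_j)|$ is bounded below for some bounded sequence $y_j$. Translating time by multiples of $t_*$ and passing to a limit, we obtain a nonzero bounded solution of $(\pd_t+\lambda_\infty-\CL)w=0$ on $\R\times\R$, with $\lambda_\infty\ge0$. This contradicts Lemma \ref{liouville}.

For the second bound, let $\lambda_j\to0$ and $\tn{F_j}\le1$. Then $W_j=\lambda_jw_j$ is bounded, and $(\pd_t-\CL)W_j=\lambda_j(F_j-W_j)\to0$ uniformly. Take any points $(y_j,t_j)$ and pass to a limit of the translates of $W_j$. If $y_j$ is bounded or tends to $-\infty$, the limit is zero by Lemma \ref{liouville} or (G2). If $y_j\to\infty$, the limit is a neutral mode with constant amplitude, by (G3). In every case, \eqref{recover} and \eqref{local} show that the functions in the definition of $\CD_+(W_j(t_j))$ tend to zero at $y_j$. This proves \eqref{entire}.

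Now let $W$ solve \eqref{sh+} and fix $t_0$. Replace $\tau(t)$ by $\tau(t_0)+\omega(t-t_0)$. This gives a time translate of $\CL$ and an additional source bounded by $C\delta|t-t_0|\tn W$. By Lemma \ref{liouville}, that source and the initial value contribute at most $C_\lambda(\|W(T)\|+\delta\tn W)$ to $W(t_0)$. The contribution of $F$, extended by zero, obeys \eqref{entire}. \qed

\section{Decay properties of the compensation equations}\label{s3}

In both compensation equations the forcing has size $a$, and its derivatives have a smaller size $a_1$. The third and higher derivatives of the solution then have size $aR^{-1/2}+a_1R$, where $R\ge1$ is at our disposal.

\subsection{Estimates for the phase}

Let $b_-\in\R$ and consider
\begin{equation}\label{HJ}
\pd_t\phi=d_-\phi_{\xi\xi}-c_g\phi_\xi+b_-\phi_\xi^2+g,\qquad\phi(T)=\text{const}.
\end{equation}

\begin{lem}\label{phase}
Let $T\ge2$ and let $\phi\in C([T,t_1];C_b^J)$ solve \eqref{HJ}. Suppose that $t\|g\|\le a$ and $t\|\pd^jg\|\le a_1$ for $1\le j\le J$. Then
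\begin{equation}\label{grad}
\|\phi_\xi(t)\|\le Ca\,t^{-1/2}\log t .
\end{equation}
If $T$ is large, depending only on $R$ and an upper bound for $a$, then
\begin{equation}\label{third}
t\|\pd^j\phi(t)\|\le C(aR^{-1/2}+a_1R)\qquad(3\le j\le J).
\end{equation}
\end{lem}

\begin{proof}
We double the variables, as in \cite{AC}. For $r\ge0$, the function $z=\phi(\xi+r,t)-\phi(\xi-r,t)$ satisfies
\[
z_t=\tfrac12d_-(z_{\xi\xi}+z_{rr})+bz_\xi+g(\xi+r,t)-g(\xi-r,t),
\]
with the bounded coefficient $b=-c_g+b_-(\phi_\xi(\xi+r,t)+\phi_\xi(\xi-r,t))$. It vanishes for $r=0$ and for $t=T$. Comparison with a solution independent of $\xi$ gives
\[
|z|\le2\int_T^t\|g(t')\|\operatorname{erf}\Bigl(\frac r{\sqrt{2d_-(t-t')}}\Bigr)dt'\le Car\int_T^t\frac{dt'}{t'\sqrt{t-t'}} .
\]
Dividing by $r$ and letting $r\to0$ proves \eqref{grad}.

Let $S_j=\sup_tt\|\pd^j\phi(t)\|$, and use Duhamel's formula from time $\max(T,t-t^{3/4})$. The initial value contributes at most $Ca\,t^{-5/4}\log t$ to $\|\pd^j\phi(t)\|$. By interpolation, $\|\pd^{j-1}(\phi_\xi^2)\|\le C\|\phi_\xi\|\|\pd^j\phi\|$. So the quadratic term contributes at most $Ca\,t^{-1/8}(\log t)S_j/t$, which can be absorbed. The forcing contributes at most
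\[
\frac Ct\Bigl(\int_0^Ra_1\,d\sigma+\int_R^\infty a\sigma^{-3/2}d\sigma\Bigr).
\]
This proves \eqref{third}.
\end{proof}

\subsection{Estimates for the amplitude}

Put
\[
\Gamma_0=(t+y^2)^{-5/2},\qquad B_0=t^{-3/2}ye^{-y^2/(4dt)} .
\]
The function $B_0$ solves $\pd_tB=dB_{yy}$. For a forcing $h$ that is odd in $y$, consider
\begin{equation}\label{heat}
\pd_tB=dB_{yy}+h,\qquad B(T)=B_0(T),\qquad s(t):=B_y(0,t).
\end{equation}

\begin{lem}\label{amp}
Let $1\le R\le T$. Suppose that $|h|\le a\Gamma_0$ and $|\pd^jh|\le a_1\Gamma_0$ for $1\le j\le J$, on $[T,t_1]$. Then
\begin{gather}
|\pd_y(B-B_0)|\le CaT^{-1/2}\,t\Gamma_0,\label{B1}\\
|\pd_y^jB|\le C(1+aR^{-1/2}+a_1R)\Gamma_0\qquad(3\le j\le J).\label{B3}
\end{gather}
If the assumptions hold for all $t\ge T$, then $t^{3/2}s(t)=s_\infty+O(at^{-1/2})$ for some $s_\infty\in\mathbb C$.
\end{lem}

\begin{proof}
We estimate $\pd^jH_\sigma^+*h(t')$, where $\sigma=t-t'$.

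If $t'\ge t/2$, then $\Gamma_0(y-y',t')\le C\Gamma_0(y,t)(1+|y'|/\sqrt t)^5$. So the convolution is bounded both by $Ca\sigma^{-j/2}\Gamma_0(y,t)$ and by $Ca_1\Gamma_0(y,t)$. Integration in $t'$ gives $Cat^{1/2}\Gamma_0$ for $j=1$, and $C(aR^{-1/2}+a_1R)\Gamma_0$ for $j\ge3$.

If $t'\le t/2$, oddness turns the convolution into
\[
\int_0^\infty\bigl(\pd^jH_\sigma^+(y-y')-\pd^jH_\sigma^+(y+y')\bigr)h(y',t')\,dy' .
\]
When $|y|\le\sqrt t$ or $y'\le|y|/2$, the bracket is at most $Cy't^{(3-j)/2}\Gamma_0(y,t)$, and $\int_0^\infty y'|h|\,dy'\le Ca\,t'^{-3/2}$. In the remaining region $|h(y',t')|\le Ca\Gamma_0(y,t)$, which contributes $Ca\,t^{-j/2}\Gamma_0(y,t)$. Integration over $T\le t'\le t/2$ gives $CaT^{-1/2}t^{(3-j)/2}\Gamma_0$. Since $|\pd^jB_0|\le C\Gamma_0$ for $j\ge3$, this proves \eqref{B1} and \eqref{B3}.

Finally, with $c_d=(2d)^{-1}(4\pi d)^{-1/2}$,
\[
s(t)=t^{-3/2}+c_d\int_T^t\!\int_\R y'\sigma^{-3/2}e^{-y'^2/(4d\sigma)}h\,dy'dt' .
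\]
The part $t'\ge t/2$ is $O(at^{-2})$. For $t'\le t/2$ we have $|\sigma^{-3/2}e^{-y'^2/(4d\sigma)}-t^{-3/2}|\le Ct^{-5/2}(t'+y'^2)$, and this error also contributes $O(at^{-2})$. Since $\int_{t/2}^\infty\int|y'h|\le Cat^{-1/2}$, the last assertion holds with $s_\infty=1+c_d\int_T^\infty\int y'h$.
\end{proof}

\section{A proof of Theorem \ref{main}}\label{s4}

In this section $o(1)$ denotes a quantity that tends to zero as $T\to\infty$, uniformly in space, in time and in the length of the time interval. All other parameters are held fixed in this limit. Constants $C$ are independent of $\lambda$, $R$ and the bootstrap constants.

\subsection{Analysis of the wake}

We first show that the wave train withstands a forcing of size $1/t$ on the whole line.

\begin{prop}\label{wake}
For every $K\ge1$ there are $T_K$ and $C_K$ with the following property. Let $T\ge T_K$, and let $\tilde u\in C([T,t_1];C_b)$ solve $\CN(\tilde u)=h$. Suppose that, for some constant $\phi_0$,
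\[
\|h(t)\|\le K/t,\qquad\|\tilde u(T)-U(\kappa\xi+\omega T+\phi_0)\|\le K/T .
\]
Then there is a function $\phi$ such that, on $[T,t_1]$,
\[
\|\phi_\xi(t)\|+\|\tilde u(t)-U(\kappa\xi+\omega t+\phi)\|\le C_Kt^{-1/2}\log t .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the ansatz.} Normalize the eigenfunction of $L(\ell)$ for $\Lambda(\ell)$ so that its product with $U^*$ has mean $1$. Its expansion is $U'+i\ell U_1-\ell^2U_2+O(\ell^3)$, with real smooth $U_1,U_2$. For a solution $\phi$ of \eqref{HJ}, put $\theta=\kappa\xi+\omega t+\phi$ and
\[
\CV=U(\theta)+U_1(\theta)\phi_\xi+U_2(\theta)\phi_{\xi\xi}+U_3(\theta)\phi_\xi^2 ,
\]
where $U_3$ and $b_-$ are still to be chosen. Eliminating $\phi_t$ by \eqref{HJ}, we find $\CN(\CV)=U'(\theta)g+\CR_0+\CR_1$, where
\[
\CR_1=(U_1'\phi_\xi+U_2'\phi_{\xi\xi}+U_3'\phi_\xi^2)g+(U_1+2U_3\phi_\xi)g_\xi+U_2g_{\xi\xi}.
\]
The term $\CR_0$ is a smooth function of $\theta\in\T$ and $\phi_\xi,\dots,\pd^J\phi$, and it vanishes when these derivatives do.

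The linear part of $\CR_0$ has the symbol
\[
\bigl(-ic_g\ell-d_-\ell^2-L(\ell)\bigr)(U'+i\ell U_1-\ell^2U_2)=O(\ell^3),
\]
so it contains only derivatives of order at least three. The coefficient of $\phi_\xi^2$ in $\CR_0$ is $b_-U'-L(0)U_3+U_4$, where $U_4$ does not depend on $b_-$ or $U_3$. Choose $b_-$ so that $b_-U'+U_4$ is orthogonal to $U^*$, and then $U_3$ so that the coefficient vanishes. Put $D_1=|\phi_\xi|$, $D_2=|\phi_{\xi\xi}|$ and $D_3=\sum_{j=3}^J|\pd^j\phi|$. As long as these are at most $1$,
\begin{equation}\label{res-}
|\CR_0+\CR_1|\le C\bigl(D_3+|g_\xi|+|g_{\xi\xi}|+D_1^3+(D_1+D_2)(D_2+|g|)\bigr).
\end{equation}

\emph{Step 2: the splitting.} Set $v=\tilde u-\CV$. We define $\phi$ by the compensation equation \eqref{HJ}, with
\[
g=\lambda\Pi_-v,\qquad\phi(T)=\phi_0 .
\]
This is a semilinear heat equation. Its nonlinearity is locally Lipschitz from $C_b^J$ to $C_b^{J-1}$ on the set $\|\phi_\xi\|<|\kappa|/2$. So it has a local solution, which continues as long as it stays bounded in $C_b^J$ and $\|\phi_\xi\|\le|\kappa|/4$. The function $W=tv$ solves the time shifted equation \eqref{sh-}, with
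\[
F=\lambda W-Z_-\Pi_-(\lambda W)+v+t\bigl[h-\CR_0-\CR_1+f(\CV+v)-f(\CV)-f'(U(\theta))v\bigr].
\]

\emph{Step 3: the estimates.} Consider an interval $[T,t_2]$ on which $\|\phi_\xi\|\le|\kappa|/4$ and $V:=\lambda\tn W\le K_1$. Put $V_1=\sup_t\CD_-(\lambda W)$ and $N=\tn F$. Lemma \ref{phase} applies with $a=CV$ and $a_1=V_1\le CV$. Together with $\|D_2\|^2\le C\|D_1\|\|D_3\|$, it gives
\[
D_1\le CK_1t^{-1/2}\log t,\qquad D_2\le C_{K_1,R}\,t^{-3/4}\log t,\qquad tD_3\le C(R^{-1/2}V+RV_1).
\]
Hence all nonlinear terms in \eqref{res-} and in the bracket defining $F$ are $o(1)/t$. Moreover, we may take $\delta=o(1)$ in Theorem \ref{shift}. We obtain
\begin{equation}\label{loop}
\begin{gathered}
N\le C(K+R^{-1/2}V+RV_1)+o(1),\\
V\le CN+C_\lambda K+o(1),\qquad V_1\le\gamma(\lambda)N+C_\lambda K+o(1).
\end{gathered}
\end{equation}

Choose first $R$ large and then $\lambda$ small, so that substituting the last two inequalities into the first gives $N$ a coefficient at most $1/2$. These choices do not depend on $K$ or $K_1$. We get $V\le C'K+o(1)$, where $C'\ge1$ is independent of $K_1$.

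Take $K_1=3C'K$. For large $T$ we then have $V\le2C'K$ and $\|\phi_\xi\|\le|\kappa|/8$. Both assumed bounds are improved, so by continuity they hold on $[T,t_1]$. The conclusion follows from $|\tilde u-U(\theta)|\le|v|+C(D_1+D_2)$.
\end{proof}

\subsection{Analysis of the leading edge}

We translate time and space so that the solution starts at $t=T$, with
\[
u(\xi,T)=u_0\bigl(\xi+\tfrac3{2\eta}\log T\bigr).
\]
It exists as long as it stays bounded. During that time $\|u(t)\|_Y$ is locally bounded, since $|f(u)|\le C|u|$ on bounded sets.

Let $B$ be an odd solution of \eqref{heat} with $|t^{3/2}s-1|<1$. Define real functions $X(t)$ and $\Theta(t)$ by
\begin{equation}\label{XT}
-\nu_*X+i\Theta=\log s,\qquad\text{that is,}\quad X=\eta^{-1}\log|s|,\quad\Theta=kX+\arg s .
\end{equation}
Put $y=\xi-X(t)$, $\tau=\omega t+\Theta(t)$ and $A=B/s$, and set
\[
\CU=q(y,\tau)+\chi(y)\RE\{e^{\nu_*y+i\tau}E[A-y]\},\qquad v=u-\CU,\qquad w=\varpi v .
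\]
We regard $v$ and $w$ as functions of $(y,t)$. We define $B$ by the compensation equation \eqref{heat}, with
\begin{equation}\label{comp}
h(y,t)=s(t)\bigl(g(y,t)-g(-y,t)\bigr),\qquad g=\lambda\Pi_+w .
\end{equation}

By (H2), $q^\sharp=q-\chi\RE\{e^{\nu_*y+i\tau}E[y]\}$ satisfies $|\varpi\,\pd_y^i\pd_\tau^jq^\sharp|\le C_{i,j}e^{-\mu|y|}$, and
\[
\CU=q^\sharp+\chi\RE\{e^{\nu_*y+i\tau}E[A]\}.
\]
Together with \eqref{local}, this shows that $h$ is a locally Lipschitz function of $B$ in the space of odd functions with $\sum_{j\le J}\|\langle y\rangle^5\pd^jB\|<\infty$. So \eqref{heat}, \eqref{comp} has a local solution. It continues as long as $u$ exists, $B$ stays bounded in this space, and $|t^{3/2}s-1|\le1/2$. At $t=T$ we have $\CU=u_T$ and $v=u_0-u_T$.

Since $g$ vanishes near $y=0$, we have $\dot s/s=dA_{yyy}(0,t)$. Since $A-y$ vanishes to third order at $y=0$,
\begin{equation}\label{basic}
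|\dot X|+|\dot\Theta|\le C\|\pd^3A\|,\qquad|\CU-q|\le C\chi\langle y\rangle^3e^{-\eta y}\|\pd^3A\| .
\end{equation}

\begin{lem}\label{residual}
If $\|\pd^3A\|\le1$, then $\varpi\CN(\CU)=Z_+g+\CR$, where
\[
|\CR|\le C\Bigl(|g_y|+|g_{yy}|+\sum_{j=3}^J|\pd^jA|+|\dot X|\sum_{j=1}^3|\pd^jA|+e^{-\mu|y|}\sum_{j=3}^J\|\pd^jA\|\Bigr).
\]
\end{lem}

\begin{proof}
By (H1) and (H2), there is a vector polynomial $\mathbf r$ of degree at most $2m-1$ with
\[
\bigl(i\omega+dz^2-\CA(\nu_*+z)\bigr)(\be_0+z\be_1+z^2\be_2)=z^3\mathbf r(z).
\]
By \eqref{XT}, $\CU-q=\chi\RE\{e^{\nu_*\xi+i\omega t}E[B-sy]\}$. We apply $\pd_t-\CA(\pd_\xi)$ at fixed $\xi$. Up to commutators with $\chi$, the result is
\[
\chi\RE\Bigl\{e^{\nu_*y+i\tau}\Bigl(E[g-\dot XA_y]+\mathbf r(\pd_y)A_{yyy}-E\bigl[(\dot s/s)y-\dot X\bigr]\Bigr)\Bigr\}.
\]
On the other hand, \eqref{XT} gives
\[
\CN(q(y,\tau))=\dot\Theta q_\tau-\dot Xq_y=\chi\RE\bigl\{e^{\nu_*y+i\tau}E[(\dot s/s)y-\dot X]\bigr\}+O\bigl((|\dot X|+|\dot\Theta|)\varpi^{-1}e^{-\mu|y|}\bigr).
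\]
The terms containing $\dot s/s$ cancel in the sum. The commutators are supported in $1\le y\le2$ and are bounded by $C\sum_{j=3}^J\|\pd^jA\|$. Finally, $f'(0)=0$ and \eqref{basic} give $\varpi|f(\CU)-f(q)|\le Ce^{-\mu|y|}\|\pd^3A\|$.
\end{proof}

\subsection{Conclusion}

Put
\[
\Gamma=t^{3/2}\Gamma_0,\qquad W=w/\Gamma,\qquad M_0=\tn q+2\|U\|+2 .
\]
We have $t^{-1}\langle y\rangle^{-5}\le\Gamma\le t^{-1}$, and all derivatives of $\log\Gamma$ are $O(t^{-1/2})$. The assumption on $u_0$ gives $\|W(T)\|_{2m}\le C$. Consider an interval $[T,t_1]$ on which
\begin{equation}\label{boot}
V:=\lambda\tn W\le K,\qquad|t^{3/2}s-1|\le1/2,\qquad\tn u\le M_0 ,
\end{equation}
and put $V_1=\sup_t\CD_+(\lambda W)\le CV$. Below, $C_*$ denotes constants that may depend on $K$, $R$ and $\lambda$, but not on $T$ or $t_1$. We shall improve all three bounds in \eqref{boot}.

\emph{Step 1: the amplitude.} On intervals of length $2r_0$ the weight $\Gamma$ varies by a factor $1+o(1)$. So \eqref{local} gives
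\[
|g|\le CV\Gamma,\qquad|\lambda w-Z_+g|+\sum_{j=1}^J|\pd^jg|\le(V_1+o(1))\Gamma .
\]
We apply Lemma \ref{amp} with $a=CV$ and $a_1=C(V_1+o(1))$. With $Q=1+R^{-1/2}V+RV_1$ and $T$ large, we get
\begin{equation}\label{Aest}
t^{3/2}s=1+o(1),\qquad|A_y|+|A_{yy}|\le Ct\Gamma,\qquad\sum_{j=3}^J|\pd^jA|\le CQ\Gamma .
\end{equation}
The bound on $A_{yy}$ follows by interpolation on unit intervals. By \eqref{basic} and Lemma \ref{residual},
\begin{equation}\label{Rest}
|\dot X|+|\dot\Theta|+\|\CU-q\|\le CQ/t,\qquad|\CR|\le CQ\Gamma .
\end{equation}

\emph{Step 2: regularity.} In the variables $(y,t)$,
\begin{equation}\label{veq}
\pd_tv-\dot Xv_y-\CA(\pd_y)v=f(\CU+v)-f(\CU)-\CN(\CU).
\end{equation}
By \eqref{boot} and \eqref{Rest}, the right side multiplied by $\varpi/\Gamma$ is bounded by $C_*$. Thus $W$ is a bounded solution of a parabolic system with constant principal part, bounded coefficients and bounded forcing. Consequently
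\begin{equation}\label{reg}
\|W(t)\|_{2m-1}\le C_*,\qquad\|w(t)\|_{2m-1}\le C_*/t .
\end{equation}

\emph{Step 3: the wake.} We replace the front by a continuation of its wake:
\[
\bar U=U(\kappa y+\tau),\qquad\tilde u=\bar U+\chi_-(y)v .
\]
On the support of $\chi_-$ we have $\CU=q$. Hence
\begin{align*}
\CN(\tilde u)={}&(\dot\Theta-\kappa\dot X)U'-\chi_-(\dot\Theta q_\tau-\dot Xq_y)+[\pd_t-\CA(\pd_\xi),\chi_-]v\\
&+\chi_-\bigl(f(q+v)-f(q)\bigr)-\bigl(f(\bar U+\chi_-v)-f(\bar U)\bigr).
\end{align*}
For $y\le-2$ the second line is at most $C|q-\bar U||v|\le C|w|$. For $-2\le y\le-1$ it is at most $C|v|\le C|w|$. So \eqref{Rest} and \eqref{reg} give $\|\CN(\tilde u)\|\le C_*/t$. Also $\|\tilde u(T)-\bar U(T)\|\le1/T$. For large $T$, Proposition \ref{wake} therefore provides a function $\phi$ with
\begin{equation}\label{wk}
\|\phi_\xi\|+\|\tilde u-U(\kappa\xi+\omega t+\phi)\|\le C_*t^{-1/2}\log t .
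\end{equation}

For $y\le-2$ we have $u=\tilde u+q-\bar U$, and for $y\ge-2$ we have $u=q+o(1)$. Hence $\tn u\le M_0-1$.

Given $y\le-2$, choose $y'\in[0,2\pi/|\kappa|)$ with $\kappa(y'-y)\in2\pi\mathbb Z$. Then $\bar U(y)=\bar U(y')=\tilde u(y')$, so $v(y)=\tilde u(y)-\tilde u(y')$. By \eqref{wk}, $|v(y)|\le C_*\langle y\rangle t^{-1/2}\log t$. It follows that, for $y\le-2$,
\[
\varpi|v|^2=|w|^{1/2}e^{\mu y/2}|v|^{3/2}\le C_*t^{-5/4}(\log t)^{3/2}\langle y\rangle^{3/2}e^{\mu y/2}=o(1)\Gamma .
\]
For $y\ge-2$ the bound $\varpi|v|^2=o(1)\Gamma$ follows from $|v|\le C|w|$.

\emph{Step 4: the time shifted equation.} By \eqref{veq}, $W$ solves \eqref{sh+} with
\[
F=\Gamma^{-1}(\lambda w-Z_+g-\CR)+o(1).
\]
The term $o(1)$ contains three contributions. The drift $\dot Xv_y$ and the commutators with $\Gamma$ are small by \eqref{Rest} and \eqref{reg}. The nonlinear term satisfies
\[
\varpi|f(\CU+v)-f(\CU)-f'(q)v|\le C\bigl(|\CU-q||w|+\varpi|v|^2\bigr)=o(1)\Gamma .
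\]
Let $N=\tn F$. Steps 1--3 and Theorem \ref{shift}, with $\delta=\sup|\dot\Theta|=o(1)$, give
\begin{gather*}
N\le C(1+R^{-1/2}V+RV_1)+o(1),\\
V\le CN+C_\lambda+o(1),\qquad V_1\le\gamma(\lambda)N+C_\lambda+o(1).
\end{gather*}
As for \eqref{loop}, we fix $R$ large and then $\lambda$ small. We obtain $V\le K'+o(1)$, where $K'$ is independent of $K$ and may be taken larger than $\lambda\|W(T)\|$.

Now take $K=K'+2$ and $T$ large. All three bounds in \eqref{boot} are strictly improved. By continuity, $u$ and $B$ are global and \eqref{boot} holds for all $t\ge T$.

\emph{Step 5: asymptotics.} By Lemma \ref{amp} and \eqref{boot}, $t^{3/2}s=s_\infty+O(t^{-1/2})$ with $|s_\infty-1|\le1/2$. So \eqref{XT} gives
\[
X=-\frac3{2\eta}\log t+\text{const}+O(t^{-1/2}),\qquad\Theta=-\frac{3k}{2\eta}\log t+\text{const}+O(t^{-1/2}).
\]
For $y\ge-L-1$ we have $|u-q(y,\tau)|\le C_Lt^{-1}$, by \eqref{Rest} and \eqref{reg}. Since $q$ has bounded derivatives, undoing the translations gives \eqref{conv}. Estimate \eqref{wakeconv} follows from \eqref{wk} and the identity $u=\tilde u+q-\bar U$ for $y\le-2$. For bounded $y$ or bounded $t$ it is trivial. \qed

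\section{A proof of Theorem \ref{examples}}\label{s5}

\subsection{The Swift--Hohenberg equation}

Here $\CP(\nu)=\varepsilon^2-(1+\nu^2)^2$. With the stated values of the parameters, a direct expansion gives
\begin{equation}\label{SHop}
\CL_+=-S^2+4\eta(\pd_y^3+3k^2\pd_y),\qquad S=\pd_y^2+k^2 .
\end{equation}
This yields (H1), with $d=4k^2+12i\eta k$. Note that $\varepsilon=2\eta+O(\eta^3)$ and $\kappa=1+O(\eta^2)$.

\emph{Hypothesis {\rm(H3)}.} We use the classical result on rolls inside the Eckhaus band \cite{CE2,Mi,Sc}. For small $\varepsilon$ and $(1-\kappa^2)^2\le\varepsilon^2/4$, equation \eqref{SH} has an even steady state $U(\kappa x)$ with
\[
U(\theta)=\tfrac2{\sqrt3}\bigl(\varepsilon^2-(1-\kappa^2)^2\bigr)^{1/2}\cos\theta+O(\varepsilon^3)
\]
in every $C^j(\T)$. Its self-adjoint Bloch operators have negative spectrum, except for a simple zero eigenvalue at $\ell=0$. This eigenvalue continues to $-d_-\ell^2+O(\ell^4)$ with $d_->0$. Since $\omega=c\kappa$, the operator $L(\ell)$ is this Bloch operator plus $ic\ell$. So (H3) holds with $c_g=-c$.

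\emph{An energy estimate.} Let $w$ be a real solution of $\pd_tw=\CL_+w-Vw$, with $V\ge0$ bounded and with $w$ and its derivatives bounded. Let $\Psi=\psi(y/L)^2$, where $\psi\in C_0^\infty(\R)$ equals $1$ near $0$. Integration by parts in \eqref{SHop} gives
\begin{align*}
\frac12\frac d{dt}\int\Psi w^2&=-\int\Psi\bigl((Sw)^2+Vw^2\bigr)-\int Sw\,(2\Psi'w_y+\Psi''w+6\eta\Psi'w)+\eta\int\Psi'''w^2\\
&\le-\int\Psi\bigl(\tfrac12(Sw)^2+Vw^2\bigr)+C_w/L .
\end{align*}
Suppose that a complex solution of this kind satisfies $w(t+t_*)=\rho w(t)$ with $|\rho|\ge1$. Add the estimates for its real and imaginary parts, integrate over a period, and let $L\to\infty$. We find $Sw=0$ and $Vw=0$. If $V$ is a positive multiple of $q^2$ and $q(\cdot,\tau)\not\equiv0$ for every $\tau$, then $w=0$. Taking $w=e^{\eta y}p$ and $V=3q^2$ proves (H4), once the front has been constructed.

\emph{Hypothesis {\rm(H2)}.} Fronts for small $\varepsilon$ were constructed in \cite{CE1,EW}. We give a direct proof, because we need the precise tail at the critical speed. We look for $q=\eta Q(Y,\theta)$ with $Y=\eta y$ and $\theta=\kappa y+\tau$. The equation becomes $\mathsf mQ=Q^3$, where $\mathsf m$ acts on $e^{ZY+ij\theta}$ as multiplication by
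\[
\mathsf m_j(Z)=\eta^{-2}\bigl(\CP(\eta Z+ij\kappa)+c\eta Z\bigr).
\]
For $|\RE Z|\le2$, put $\ell=\IM Z$ and $\varsigma=\eta^{-1}|1-(\eta\ell+j\kappa)^2|$. Separating real and imaginary parts gives, for small $\eta$,
\[
\RE\mathsf m_j\le C_0-\varsigma^2/2,\qquad|\IM\mathsf m_j|\ge8|\ell|-C(1+\varsigma^2).
\]
Thus, with $C_1=C_0+1$,
\begin{equation}\label{symbol}
|\mathsf m_j(Z)-C_1|\ge C^{-1}(1+\varsigma^2+|\ell|).
\end{equation}
If $\varsigma+|\ell|$ stays bounded as $\eta\to0$, then $j=\pm1$. Moreover, $\mathsf m_{\pm1}(Z)\to4(Z+1)^2$ locally uniformly. Hence $(\mathsf m_j-C_1)^{-1}$ converges to $1_{|j|=1}(4(Z+1)^2-C_1)^{-1}$, uniformly in $j$ and in the strip.

Let $\CH$ be the Hilbert space of real functions with $\cosh(Y/2)\pd_Y^i\pd_\theta^jw\in L_2(\R\times\T)$ for $i,j\le1$. It is an algebra, and its elements are $O(e^{-|Y|/2})$. Let $P_1$ be the projection onto $\cos\theta$ and $\sin\theta$. By Plancherel's theorem on the lines $\RE Z=\pm1/2$,
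\[
\mathsf K_\eta:=(\mathsf m-C_1)^{-1}\to\mathsf K_0:=\bigl(4(\pd_Y+1)^2-C_1\bigr)^{-1}P_1
\]
in operator norm on $\CH$.

Let $a$ be the critical Fisher--KPP front, that is, $(\pd_Y+1)^2a=a^3$ with $a(-\infty)=1$ and $a(\infty)=0$. It reaches its limits at the rates $e^{(\sqrt3-1)Y}$ and $Ye^{-Y}$. Put $\tilde U=U/\eta$, so that $\tilde U=\tilde U_0+O(\eta^2)$ with $\tilde U_0=\frac4{\sqrt3}\cos\theta$. Put $Q^0=a\tilde U$. Expanding $\mathsf m$ in powers of $\pd_Y$ and using the equation of the roll, we find
\[
r_\eta:=\mathsf mQ^0-(Q^0)^3\to r_0:=(a-a^3)\tilde U_0^3+(8a'+4a'')\tilde U_0\quad\text{in }\CH .
\]
Since $P_1\tilde U_0^3=4\tilde U_0$, we have $P_1r_0=0$. The equation for $w=Q-Q^0$ is
\[
\mathcal F_\eta(w):=w-\mathsf K_\eta\bigl[(Q^0+w)^3-(Q^0)^3-C_1w-r_\eta\bigr]=0 .
\]
As $\eta\to0$, $\mathcal F_\eta$ converges in $C^1$ on bounded sets to a map $\mathcal F_0$ with $\mathcal F_0(0)=0$.

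The derivative $\mathcal F_0'(0)$ is surjective. Indeed, on the $\cos\theta$ and $\sin\theta$ components this amounts to solving
\[
(\pd_Y+1)^2w-ba^2w=h,\qquad b=3\ \text{or}\ b=1,
\]
with the weight $\cosh(Y/2)$. At $-\infty$ the characteristic roots $-1\pm\sqrt b$ differ from $1/2$, so there is a solution with the required decay on a left half line. At $+\infty$ both roots equal $-1$, so its continuation also has the required decay. Using a bounded right inverse and the contraction principle, we obtain a zero $w\in\CH$ of $\mathcal F_\eta$ for small $\eta$. By parabolic regularity, $q$ is smooth and approaches $U$ and $0$ at the rate $e^{-|Y|/2}$, with all derivatives.

Now $\mathsf m(\chi(Y)Q)$ vanishes for $Y\le1$ and is $O(e^{-3Y/2})$ with all derivatives. In the Laplace inversion formula for $\chi Q$, we move the contour from $\RE Z=-1/4$ to $\RE Z=-5/4$. By \eqref{symbol} and Hurwitz's theorem, only $\mathsf m_{\pm1}$ vanish in this strip, each exactly twice. By (H1), these zeros are the double root $(\nu_*-i\kappa)/\eta$ and its conjugate. Therefore
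\[
q=\RE\{e^{\nu_*y+i\tau}(b_1y+b_0)\}+O(e^{-5\eta y/4}),
\]
with all derivatives. If $b_1=0$, the energy estimate with $w=e^{\eta y}q$ and $V=q^2$ would give $q=0$. So $b_1\ne0$, and (H2) holds with the eigenvector $b_1+b_0z$.

\subsection{The complex Ginzburg--Landau equation}

In complex notation, $\CA(\pd_y)=(1+i\alpha)(\pd_y-\nu_*)^2+i$. As a real system it has this symbol and the conjugate one. So (H1) holds with $d=1+i\alpha$, and with an eigenvector that does not depend on $z$. The stated values of $\kappa$ and $r$ satisfy
\begin{equation}\label{plane}
(1+i\alpha)(i\kappa-\nu_*)^2=(1+i\beta)r^2,\qquad(\beta-\alpha)\kappa=\sqrt{1+\beta^2}-\sqrt{1+\alpha^2}.
\end{equation}
In particular, $re^{i(\kappa y+t)}$ is a solution in the moving frame.

\emph{Hypothesis {\rm(H3)}.} Writing $u=re^{i(\kappa y+t)}(1+p)$ and linearizing gives a system with constant coefficients. At frequency $\ell\in\R$ its eigenvalues are
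\[
\Lambda_\pm(\ell)=i\ell(c-2\alpha\kappa)-\ell^2-r^2\pm\sqrt{z(\ell)},\qquad z(\ell)=r^4(1+\beta^2)-(\alpha\ell^2+\beta r^2-2i\kappa\ell)^2 .
\]
The eigenvalues of $L(\ell)$ are $\Lambda_\pm(\ell+j\kappa)-ij$ for $j\in\mathbb Z$. For $b>0$, the inequality $|\RE\sqrt z|<b$ is equivalent to $\RE z+(\IM z)^2/(4b^2)<b^2$. With $b=\ell^2+r^2$ and $\ell\ne0$, this is \eqref{stab}. At $\ell=0$ the eigenvalues are $0$ and $-2r^2$. Expanding the first one gives
\[
c_g=-2\sqrt{1+\beta^2}<0,\qquad d_-=1+\alpha\beta-2(1+\beta^2)\kappa^2/r^2 .
\]
The case $\ell=0$ of \eqref{stab} says that $d_->0$. This proves (H3).

The inequality $d_->0$ implies $1+\alpha\beta>0$. It also implies $\beta^2<3$. To see this, write $\alpha=\tan a$ and $\beta=\tan b$, with $|a|,|b|<\pi/2$. Then $d_->0$ becomes
\[
\cos(b-a)\cos^2b>1-\cos(a+b).
\]
If $b\ge\pi/3$, this forces $b-a<\pi/2$, so $\sigma=a+b\in(\pi/6,\pi)$. The left side is then at most $(\sigma-\pi/6)/4$, and the right side is at least $2\sigma^2/\pi^2$, which is larger. The case $b\le-\pi/3$ is symmetric.

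\emph{Hypothesis {\rm(H2)}.} We seek $q=e^{i\tau}a(y)$. The function $B=e^{-\nu_*y}a$ must solve
\[
B''=\varrho|a|^2B,\qquad\varrho=\frac{1+i\beta}{1+i\alpha},\qquad\RE\varrho>0 .
\]
By \eqref{plane}, $\varrho r^2=\eta^2(1+i\vartheta)^2$ with $\vartheta=(\kappa-k)/\eta$. Hence $|\vartheta|<1$. Put $|a|^2=r^2z_0$ and $B'/B=\eta(z_1+i\vartheta z_2)$. In the variable $\eta y$ it suffices to solve
\[
z_0'=2z_0(z_1-1),\qquad z_1'=(1-\vartheta^2)z_0-z_1^2+\vartheta^2z_2^2,\qquad z_2'=2z_0-2z_1z_2 .
\]
The polytope $\{0\le z_0\le z_1\le1,\ z_0\le z_2\le1\}$ is forward invariant. Indeed, $z_0=0$ is invariant, and on the other faces we have
\begin{align*}
z_1'&\le0\quad(z_1=1),&(z_1-z_0)'&\ge(3-\vartheta^2)z_0(1-z_0)\ge0\quad(z_1=z_0),\\
z_2'&\le0\quad(z_2=1),&(z_2-z_0)'&=4z_0(1-z_1)\ge0\quad(z_2=z_0).
\end{align*}

In the polytope $z_0$ is nonincreasing. An orbit on which $z_0$ is a positive constant has $z_1\equiv1$, and so it is the equilibrium $(1,1,1)$. Hence $z_0\to0$ along every other forward orbit. Take orbits starting ever closer to $(1,1,1)$, and translate them so that $z_0(0)=1/2$. A limit of these is a complete orbit that tends to $(1,1,1)$ at $-\infty$ and has $z_0\to0$ at $+\infty$.

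The characteristic polynomial at $(1,1,1)$ is $\nu^3+4\nu^2+(2+6\vartheta^2)\nu-4(1+\vartheta^2)$, which has no imaginary root. So the convergence at $-\infty$ is exponential. After a constant rotation of $a$, we have $a=re^{i\kappa y}+O(e^{\mu y})$ there.

At $+\infty$, $(a,a')$ tends to the origin, which is a sink with the double eigenvalue $\nu_*$. Hence $B''=O(e^{-\eta y})$ and $B=b_1y+b_0+O(e^{-\eta y})$. Now
\[
(|B|^2)''=2|B'|^2+2(\RE\varrho)|a|^2|B|^2>0,
\]
and $B\to0$ at $-\infty$. So $B$ is unbounded, and $b_1\ne0$. The differential equation gives the same asymptotics for the derivatives. This proves (H2).

\emph{Hypothesis {\rm(H4)}.} Let $p$ be the real or the imaginary part of a solution as in (H4), regarded as a function with values in $\R^2\simeq\mathbb C$. Then $P=e^{-\nu_*y}p$ is bounded on $\R\times[0,t_*]$ and solves
\[
P_t=(1+i\alpha)P_{yy}+iP-(1+i\beta)\bigl(2|q|^2P+q^2e^{-2iky}\bar P\bigr).
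\]
With $\Psi$ as above,
\[
\frac12\frac d{dt}\int\Psi|P|^2\le-\bigl(2-\sqrt{1+\beta^2}\bigr)\int\Psi|q|^2|P|^2+C_P/L .
\]
Add the estimates for the two parts, integrate over a period, and let $L\to\infty$. Since $|\rho|\ge1$, $\beta^2<3$ and $q$ never vanishes, we get $P=0$. This completes the proof of Theorem \ref{examples}. \qed

\end{document}
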